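\documentclass[11pt]{article}
\usepackage{times,fullpage}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dhel}{d_{\mathrm{H}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Der}{\mathsf{D}}
\newcommand{\hG}{\widehat{G}}

\title{A Quasi-Polynomial Time Algorithm for Learning Multivariate\\ Log-concave Densities up to Gaussian Noise}
\author{Claude}
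\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Learning a log-concave density on $\R^d$ in total variation distance is known to require $2^{\Omega(d)}$ samples. We show that this barrier disappears once a small amount of Gaussian noise is tolerated. Given samples from any log-concave distribution $\mu$ with covariance at most the identity, our algorithm runs in time $\exp(\poly(\log(d/\eps),1/\sigma))$ and outputs a distribution that is $\eps$-close in total variation to $\mu*N(0,\sigma^2I)$. The maximum likelihood estimator needs exponentially many samples for this task. We prove that quasi-polynomial complexity is necessary, and that the optimal number of samples is $\exp(\widetilde\Theta(\sigma^{-2}))$ for $d^{-1/4}\le\sigma\le1$. For well-conditioned log-concave densities no noise is needed: the time and sample complexity of learning them in total variation is $\exp(\widetilde\Theta(\sqrt d))$. The main algorithm rests on a structural result, which says that every smoothed log-concave distribution is close to the image of a Gaussian under a low-degree polynomial map. We learn such a map by combining stochastic localization with robust mean estimation.
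\end{abstract}

\section{Introduction}\label{sec:intro}

We study the estimation of log-concave distributions when the dimension is large and exponential resources are out of reach. We first recall what is known, and then describe our results.

\subsection{Background}

\begin{definition}[Log-concave Density and its Smoothing]
A distribution $\mu$ on $\R^d$ with density $e^{-V}$ is \emph{log-concave} if $V:\R^d\to(-\infty,\infty]$ is convex, and \emph{$s$-strongly log-concave} if $V(x)-s|x|^2/2$ is convex. It is \emph{$\kappa$-conditioned} if $V$ is $C^2$ and $I\preceq\nabla^2V\preceq\kappa I$. For $\sigma\ge0$ we write $\mu_\sigma=\mu*N(0,\sigma^2I)$.
\end{definition}

Log-concavity is a standard nonparametric assumption, and in fixed dimension it is well understood. The maximum likelihood estimator (MLE) exists~\cite{CSS10} and is minimax optimal in Hellinger distance up to logarithmic factors~\cite{KS16,CDSS18,KDR19}. Diakonikolas, Sidiropoulos and Stewart~\cite{DSS18} showed that it can be approximated in time polynomial in the dimension and the sample size (see also~\cite{ADSSV19}).

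These results do not give an efficient learner in high dimensions, because the sample size is itself exponential. Kur, Dagan and Rakhlin~\cite{KDR19} proved that every estimator needs $2^{\Omega(d)}$ samples to reach a small constant error in total variation. Their hard instances, however, differ only in a thin layer near the boundary of a convex body. Data is usually measured with limited precision, and such detail is then of little interest. This leads to the following question:
\begin{center}
\emph{Can every log-concave distribution on $\R^d$ be learned in subexponential time,\\ up to a small perturbation of each coordinate?}
\end{center}
We formalize this as learning $\mu_\sigma$ in total variation, where $\Cov(\mu)\preceq I$ and, say, $\sigma=0.01$.

The usual estimators do not benefit from this relaxation. Let $\mu=N(0,I)$ and $\sigma\le1$, and let $P$ be the convex hull of $n\le e^{d/100}$ samples $x^{(i)}$. With probability $1-o(1)$, a point $Y\sim\mu_\sigma$ satisfies
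\[
\mathrm{dist}(Y,P)\ge|Y|-\max_i x^{(i)}\cdot Y/|Y|\ge(0.99\sqrt{1+\sigma^2}-0.2)\sqrt d>1.1\,\sigma\sqrt d .
\]
Hence, if $\widehat\mu$ is supported on $P$, as the MLE and the empirical distribution are, then $\dtv(\widehat\mu_\sigma,\mu_\sigma)=1-o(1)$ with high probability.

\subsection{Our Results and Techniques}

We answer the question affirmatively. Throughout, $d\ge3$, and running time counts operations on real numbers and draws of standard Gaussians.

\begin{theorem}[Main Result]\label{thm:main}
Let $0<\sigma\le1$ and $0<\eps<1/2$. There is an algorithm that, given samples from any log-concave $\mu$ on $\R^d$ with $\Cov(\mu)\preceq I$, uses
\[
\exp\big(O(\sigma^{-10}\log^5(d/\eps))\big)
\]
samples and time, and with probability at least $1-\eps$ outputs a distribution $\widehat\nu$ such that
\[
\dtv(\widehat\nu,\mu_\sigma)\le\eps\qquad\text{and}\qquad W_2(\widehat\nu,\mu)\le\sigma\sqrt d+\eps .
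\]
Within the same time bound one can sample exactly from $\widehat\nu$, and compute at any point $y$ a randomized estimate $\widehat f(y)$ of the density of $\mu_\sigma$, with $\int\E|\widehat f(y)-\mu_\sigma(y)|\,\dd y\le\eps$.
\end{theorem}

The covariance bound only fixes the scale of the noise. It can be arranged by a linear map learned from polynomially many samples. Taking $\sigma=\alpha/\sqrt{2\ln(2d/\eps)}$ for a constant $\alpha$, we can in quasi-polynomial time generate a point that, under a suitable coupling, agrees with a fresh sample of $\mu$ to within $\alpha$ in \emph{every} coordinate, with probability $1-2\eps$. To our knowledge, no subexponential bound was known for either guarantee in Theorem~\ref{thm:main}, even on the number of samples.

Our second result determines the optimal dependence of the sample size on $\sigma$. It also shows that a polynomial bound is impossible, already for $\sigma=1$.

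\begin{theorem}[Sample Complexity]\label{thm:samples}
\leavevmode
\begin{itemize}
\item[(i)] The total variation guarantee of Theorem~\ref{thm:main} can be achieved with $\exp(O(\sigma^{-2}\log^5(d/(\sigma\eps))))$ samples.
\item[(ii)] Let $d$ be large and $0\le\sigma\le1$. Suppose that, for every $2$-conditioned $\mu$, an estimator is within total variation distance $1/4$ of $\mu_\sigma$ with probability $2/3$. Then it uses $\exp(\Omega(\min\{\sigma^{-2},\sqrt{d/\log d}\}))$ samples. If $\sigma\ge d^{-1/20}$, it uses $\exp(\Omega(\sigma^{-2}\log^2d))$ samples.
\end{itemize}
\end{theorem}

For strongly log-concave densities we match this bound in running time. This gives a result with no smoothing at all for well-conditioned densities, the standard class in the theory of sampling.

\begin{theorem}[Well-conditioned Densities]\label{thm:well}
If $\mu$ is $1$-strongly log-concave, the total variation guarantee of Theorem~\ref{thm:main} can be achieved in time $\exp(O(\sigma^{-2}\log^5(d/(\sigma\eps))))$. If $\mu$ is $\kappa$-conditioned, then in time
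\[
\exp\big(O((\kappa\sqrt d/\eps)\log^5(\kappa d/\eps))\big)
\]
one can find, with probability $1-\eps$, a sampler for a distribution $\widehat\nu$ with $\dtv(\widehat\nu,\mu)\le\eps$.
\end{theorem}

By Theorem~\ref{thm:samples}(ii) with $\sigma=0$, the exponent $\sqrt d$ is optimal up to logarithmic factors.

\paragraph{Technical Overview}
Let $X\sim\mu$, and observe $\theta_s=sX+B_s$, where $B$ is a Brownian motion. At time $S=\sigma^{-2}$, the point $\theta_S/S$ has law $\mu_\sigma$. The process satisfies $\dd\theta_s=a_s\,\dd s+\dd W_s$, where $a_s$ is the posterior mean of $X$ and $W$ is another Brownian motion, called the innovation. It therefore suffices to learn the drift $a_s$.

One could try to fit $a_s$ by a polynomial in $\theta_s$. We do this for Theorem~\ref{thm:well}. But a general log-concave law has only exponential tails, and under such tails polynomial approximation converges slowly. We instead fit $a_s$ by a polynomial in the increments of $W$, which are exactly Gaussian. We bound the Hilbert--Schmidt norms of all derivatives of $a_s$ with respect to $W$, with only logarithmic dependence on $d$. It follows that degree $\widetilde O(S)$ suffices, and this already gives Theorem~\ref{thm:samples}(i).

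The algorithmic difficulty is that $W$ is not observed. It must be reconstructed using the drift learned so far, so errors feed back into the features. Since $X$ fluctuates on the scale $\sqrt d$, a direct bound lets the errors grow by a factor $e^{\Theta(d)}$ per unit time. We control the feedback in two steps. First, Girsanov's theorem shows that the reconstructed data is close to the ideal data in Hellinger distance. We treat the discrepancy as contamination and apply robust mean estimation, whose error does not depend on the dimension. Second, robust estimation needs residuals with small covariance, which fails wherever the previous fit has a large error. We therefore keep every fit nearly Lipschitz by solving a convex program. By the logarithmic Sobolev inequality, large errors then carry only a small fraction of the total squared error. Together these steps reduce the growth factor to $\poly(d)$ per unit time, which the accuracy of the polynomial approximation can absorb.

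\subsection{Related Work}

Sample complexity bounds for the full log-concave class appear in~\cite{KS16,DKS17,CDSS18,KDR19}. The curse of dimensionality has been avoided under further structure, such as homothetic level sets~\cite{XS21} or independent components~\cite{KCR24}. Gaussian-smoothed distances were studied in~\cite{GGNP20}, where the empirical measure is shown to converge at rate $C^d/\sqrt n$. The reduction from distribution learning to drift estimation is the basis of diffusion models~\cite{CCL23}. It was combined with low-degree approximation in~\cite{GKL24,CKS24} to learn Gaussian mixtures. Hermite expansions were used to learn convex sets under a known Gaussian measure in~\cite{KOS08}, and regression of Lipschitz functions under log-concave measures is studied in~\cite{BK25}.

We use several tools from high-dimensional geometry. Stochastic localization and the control of its covariance process are due to Eldan~\cite{Eld13}; see~\cite{EM22,KL25}. Mikulincer and Shenfeld~\cite{MS21} bounded the first derivative of the map from $W$ to $X$, and Lemma~\ref{lem:derivs} extends this kind of estimate to all orders. Lemma~\ref{lem:cumulant} is the elementary direction of the relation between Poincar\'e constants, Appell polynomials and cumulants that drives the recent proofs of the KLS conjecture~\cite{BKL26,BaK26}. We need only Klartag's earlier logarithmic bound~\cite{Kla23}. Gaussian-rate polynomial approximation under strongly log-concave measures has been announced by Bizeul and Klartag; see~\cite[Appendix A]{LMV26}. Lemma~\ref{lem:jackson} is a statement of this kind, and we do not claim it as new. We prove it by adapting a computation of Klartag and Putterman~\cite{KP23}, and use it only for Theorem~\ref{thm:well}. Finally, applying a robust mean estimator to residuals times features is a known device in robust optimization~\cite{DKK19}.

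\subsection{Organization}
Section~\ref{sec:prelims} collects notation and known facts. Section~\ref{sec:algo} proves Theorem~\ref{thm:main}, assuming a structural lemma that is proved in Section~\ref{sec:structure}. Sections~\ref{sec:samples} and~\ref{sec:well} prove Theorems~\ref{thm:samples} and~\ref{thm:well}. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:prelims}

\noindent{\bf Notation and Definitions.}
We set $\ell=\ln d$ and $S=\sigma^{-2}\ge1$. The letters $c,C$ denote positive universal constants that may change from line to line, and $\gamma$ is the standard Gaussian measure. The squared Hellinger distance $\dhel^2(f,g)=\frac12\int(\sqrt f-\sqrt g)^2$ is at most $\dtv(f,g)$ and at most $\KL(f\|g)$. The quadratic Wasserstein distance is $W_2$.

For an $\R^d$-valued $k$-linear form $T$ on a Hilbert space $\mathcal H$, let $\|T\|=\sup_{|u|=1}\|u\cdot T\|_{\HS}$, where $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. This is the operator norm of $T:\mathcal H^{\otimes k}\to\R^d$. For a function $F$ we write $\|F\|_\gamma^2=\int|F|^2\dd\gamma$. If $F_i$ is the degree-$i$ part of the Hermite expansion of $F$, then
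\begin{equation}\label{eq:hermite}
\int\|\nabla^kF\|_{\HS}^2\,\dd\gamma=\sum_i i(i-1)\cdots(i-k+1)\|F_i\|_\gamma^2 .
\end{equation}
The Poincar\'e constant $C_P(\pi)$ is the least $\rho$ such that $\mathrm{Var}_\pi f\le\rho\,\E_\pi|\nabla f|^2$ for all $f$. Note that $\|\Cov(\pi)\|\le C_P(\pi)$.

\begin{fact}[\cite{Kla23,BL76}]\label{fact:poincare}
There is a universal $C_*$ such that $C_P(\pi)\le C_*\ell\,\|\Cov(\pi)\|$ for every log-concave $\pi$ on $\R^d$. If $\pi$ is $s$-strongly log-concave, then $C_P(\pi)\le1/s$.
\end{fact}

\begin{fact}[{Robust mean estimation; see~\cite[Proposition 1.5]{DKP20}}]\label{fact:robust}
Let $0<\eta\le c$ and $0<\beta<1$. Draw $\poly(M,1/\eta,1/\beta)$ samples from a distribution on $\R^M$ with covariance at most $vI$, and replace up to an $\eta$-fraction of them arbitrarily. From the resulting points, a polynomial time algorithm estimates the mean to within $C\sqrt{v\eta}$ with probability $1-\beta$.
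\end{fact}

\noindent{\bf Stochastic Localization.}
When proving upper bounds for learning $\mu_\sigma$, we assume that \emph{$\mu$ has compact support and $\Cov(\mu)\preceq2I$}. This loses nothing. Conditioning on a large ball preserves (strong) log-concavity, and changes $\mu$ arbitrarily little in total variation, in $W_2$ and in covariance. None of our algorithms or bounds depends on the radius.

Let $\pi_{s,\theta}(\dd x)\propto e^{\theta\cdot x-s|x|^2/2}\mu(\dd x)$, with mean $a(s,\theta)$ and covariance $A(s,\theta)=\nabla a(s,\theta)$. Derivatives are taken in $\theta$, and by compact support they are bounded at every order. Let $\theta_s=sX+B_s$, where $X\sim\mu$ and $B$ is an independent standard Brownian motion. Let $(\mathcal F_s)$ be the filtration of $\theta$, and put $a_s=a(s,\theta_s)$ and $A_s=A(s,\theta_s)$.

\begin{fact}[\cite{Eld13,EM22,KL25}]\label{fact:sl}
The law of $X$ given $\mathcal F_s$ is $\pi_{s,\theta_s}$. The process $W$ defined by
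\begin{equation}\label{eq:ode}
\theta_s=W_s+\int_0^sa(u,\theta_u)\,\dd u
\end{equation}
is a standard $(\mathcal F_s)$-Brownian motion, and \eqref{eq:ode} determines $\theta$ from $W$. Moreover,
\[
\dd a_s=A_s\,\dd W_s,\qquad \dd A_s=\sum_{i=1}^d\partial_iA(s,\theta_s)\,\dd W^i_s-A_s^2\,\dd s .
\]
\end{fact}

\section{Learning the Drift via Robust Mean Estimation}\label{sec:algo}

This section proves Theorem~\ref{thm:main}. We use universal constants $C_1,C_2,C_3,C_4\ge1$, chosen in this order, and a constant $C_0$ that is sufficiently large in terms of all of them. For an integer $p\ge C_0\ln(dS/\eps)$, set
\begin{equation}\label{eq:params}
\delta=e^{-p},\quad N=\lceil S/\delta^3\rceil,\quad h=S/N,\quad s_j=jh,\quad L=\sqrt{C_1p\ell},\quad D=\lceil C_1Sp^3\ell\rceil .
\end{equation}
The increments $G_j=(W_{s_j}-W_{s_{j-1}})/\sqrt h$ are independent standard Gaussians in $\R^d$. Write $G_{\le j}=(G_1,\dots,G_j)$, and define $m_j:\R^{jd}\to\R^d$ by
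\[
m_j(G_{\le j})=\E[X\mid G_{\le j}]=\E[a_{s_j}\mid G_{\le j}] .
\]
Let $\mathcal P_j$ be the space of polynomial maps $\R^{jd}\to\R^d$ of degree at most $D$. We view $\mathcal P_{j-1}$ as a subspace of $\mathcal P_j$, and abbreviate $F(G_{\le j})$ to $F(G)$. Let $P_j^*$ be the orthogonal projection of $m_j$ onto $\mathcal P_j$ in $L^2(\gamma)$. We measure how far a map $F$ is from being $L$-Lipschitz by the convex functional
\[
\Lambda(F)=\big\|(\|\nabla F\|-L)_+\big\|_\gamma .
\]
The next lemma, proved in Section~\ref{sec:structure}, contains everything that this section needs from log-concavity.

\begin{lemma}[Low-degree Structure]\label{lem:structure}
For $0\le j<N$ we have:
\begin{itemize}
\item[(i)] $\E|a_s-m_j(G)|^2\le\delta^2$ for all $s\in[s_j,s_{j+1}]$;
\item[(ii)] $\|m_j-P_j^*\|_\gamma\le\delta$;
\item[(iii)] $\Lambda(m_j)\le\delta$ and $\Lambda(P_j^*)\le2\delta$;
\item[(iv)] $\Pr[\,\|A_{s_j}\|>\min\{L^2,1/s_j\}\,]\le\delta^2$.
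\end{itemize}
\end{lemma}

A hypothesis is a sequence of maps $P_j\in\mathcal P_j$, $0\le j<N$. It defines the polynomial map
\begin{equation}\label{eq:decode}
\Psi(g_1,\dots,g_N)=\frac1S\sum_{j<N}\big(\sqrt h\,g_{j+1}+hP_j(g_{\le j})\big),
\end{equation}
and we let $\widehat\nu$ be the law of $\Psi(G)$. It also defines a randomized \emph{encoding} $\hG$ of a sample $X$:
\begin{equation}\label{eq:encode}
\hG_{j+1}=Z_{j+1}+\sqrt h\,\big(X-P_j(\hG_{\le j})\big),
\end{equation}
where the $Z_j$ are fresh standard Gaussians. Computing $\hG_{\le j}$ requires only $P_0,\dots,P_{j-1}$. For every hypothesis, $\Psi(\hG)=X+(\sqrt h/S)\sum_jZ_j$ has law exactly $\mu_\sigma$. For an accurate hypothesis, $\hG$ can stand in for the unobserved $G$.

\begin{lemma}\label{lem:girsanov}
For fixed $P_0,\dots,P_{j-1}$,
\[
\KL\big(\mathrm{law}(X,G_{\le j})\,\big\|\,\mathrm{law}(X,\hG_{\le j})\big)\le\frac12\sum_{i<j}\int_{s_i}^{s_{i+1}}\E|a_s-P_i(G)|^2\,\dd s\le h\sum_{i<j}\big(\delta^2+\|P_i-m_i\|_\gamma^2\big).
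\]
\end{lemma}
\begin{proof}
Condition on $X$. We have $\dd W_s=\dd B_s+(X-a_s)\dd s$, where $a_s$ is a bounded adapted functional of $W$. The $\hG_i$ are distributed as the normalized increments of a process with $\dd\widehat W_s=\dd B_s+(X-P_i(\hG))\dd s$ on $[s_i,s_{i+1}]$. This second drift is constant on each step, so the process has the usual Girsanov density with no further integrability condition. By Girsanov's theorem, the middle expression is the KL divergence between the two path laws, averaged over $X$. Passing to increments can only decrease it. The second inequality follows from Lemma~\ref{lem:structure}(i).
\end{proof}

To exploit this, we extend Fact~\ref{fact:robust} to perturbations in Hellinger distance.

\begin{lemma}\label{lem:robust}
Let $Q,Q_0$ be distributions on $\R^M$ with $\dhel^2(Q,Q_0)\le\eta\le c$ and $\E_{Q_0}[\xi\xi^\top]\preceq vI$. Given $\eta$ and samples from $Q$, one can estimate the mean of $Q_0$ to within $C\sqrt{v\eta}$, with probability $1-\beta$, in time $\poly(M,1/\eta,1/\beta)$.
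\end{lemma}
\begin{proof}
Let $q,q_0$ be the densities with respect to a common measure. On $\{q>4q_0\}$ we have $q\le4(\sqrt q-\sqrt{q_0})^2$, so this set has $Q$-measure at most $8\eta$. Let $Q_1$, with density $q_1$, be $Q$ conditioned on its complement. Then $q_1\le8q_0$ and $\dhel(Q_1,Q_0)\le\sqrt{8\eta}+\sqrt\eta\le4\sqrt\eta$. For a unit vector $u$, Cauchy--Schwarz gives
\[
\Big|\int(u\cdot\xi)(q_1-q_0)\Big|^2\le\int(\sqrt{q_1}-\sqrt{q_0})^2\cdot2\int(u\cdot\xi)^2(q_1+q_0)\le32\eta\cdot18v .
\]
With probability $1-\beta/2$, a large sample from $Q$ is a sample from $Q_1$ in which at most a $16\eta$-fraction has been replaced. Since $\Cov(Q_1)\preceq8vI$, Fact~\ref{fact:robust} applies.
\end{proof}

The next lemma says that a nearly Lipschitz function of tiny norm cannot owe much of that norm to large values.

\begin{lemma}\label{lem:tail}
Let $F$ be a smooth $\R^d$-valued map with $\|F\|_\gamma^2\le e^{-p}$ and $\|\nabla F\|\le2L+\psi$ pointwise, for some function $\psi\ge0$. Then for $v\ge4$,
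\[
\int|F|^2\,\one\{|F|^2>v\}\,\dd\gamma\le\frac{256L^2}{pv}\|F\|_\gamma^2+\|\psi\|_\gamma^2 .
\]
\end{lemma}
\begin{proof}
Let $\varphi=(|F|-\sqrt v/2)_+$. Markov's inequality gives $\gamma(\varphi>0)\le4\|F\|_\gamma^2/v\le e^{-p}$. By Jensen's inequality, $\mathrm{Ent}_\gamma(\varphi^2)\ge\|\varphi\|_\gamma^2\ln(1/\gamma(\varphi>0))\ge p\|\varphi\|_\gamma^2$. The Gaussian logarithmic Sobolev inequality gives
\[
\mathrm{Ent}_\gamma(\varphi^2)\le2\|\nabla\varphi\|_\gamma^2\le16L^2\gamma(\varphi>0)+4\|\psi\|_\gamma^2\le64L^2\|F\|_\gamma^2/v+4\|\psi\|_\gamma^2 .
\]
The claim follows, because $|F|\le2\varphi$ when $|F|^2>v$, and $p\ge16$.
\end{proof}

We can now describe the algorithm. Take $p=\lceil C_0(S\ell+\ln(1/\eps))\rceil$, which is at least $C_0\ln(dS/\eps)$, and $\beta=\eps/(4N)$. Let $C_3=(2C_2+1)^2$ and $C_4=2000\,C_1C_3$, and define
\[
v_j=C_4\ell+\min\{L^2,1/s_j\},\qquad\eta_j=\delta^2\prod_{i<j}(1+2C_3hv_i).
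\]
Since $hL^2\le1$, we have $v_{j-1}\le2v_j$ and $h\sum_{j<N}v_j\le C_4S\ell+2+\ln(SL^2)$. As $C_0$ is large, it follows that for all $j\le N$,
\begin{equation}\label{eq:small}
\eta_j\le e^{-3p/2}\qquad\text{and}\qquad6C_3v_j\eta_j\le e^{-p}.
\end{equation}
Let $H_j$ be the vector of orthonormal Hermite polynomials of degree at most $D$ on $\R^{jd}$. We identify each $q\in\mathcal P_j$ with its array of Hermite coefficients. Under this identification $\|q\|_\gamma$ is the Euclidean norm, and $\langle x\otimes H_j(g),q\rangle=x\cdot q(g)$.

\begin{algorithm}[ht]
\caption{Learning a smoothed log-concave distribution}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Samples from $\mu$, and parameters $\sigma,\eps$.}
\Output{A polynomial map $\Psi$.}
Let $P_0$ be the empirical mean of $\lceil2d/(\beta\delta^2)\rceil$ samples.\\
\For{$j=1$ \KwTo $N-1$}{
Step 1. Draw fresh samples $X$, encode each by \eqref{eq:encode}, and form $\widehat\xi=(X-P_{j-1}(\hG))\otimes H_j(\hG)$.\\
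Step 2. Apply Lemma~\ref{lem:robust} with $\eta=8\eta_j$ to these vectors. Add the result to $P_{j-1}$, and call the sum $\widetilde P_j$.\\
Step 3. Let $P_j$ minimize $\Lambda(P)^2$, up to an additive $\delta^2$, over the ball $\{P\in\mathcal P_j:\|P-\widetilde P_j\|_\gamma\le C_2\sqrt{v_j\eta_j}\}$.
}
\Return{the map $\Psi$ of \eqref{eq:decode}.}
\end{algorithm}

We implement Step 3 by projected stochastic subgradient descent, with failure probability $\beta$. Its cost is bounded in the proof of the theorem.

\begin{lemma}\label{lem:induction}
With probability at least $1-\eps/2$, for all $j<N$,
\begin{equation}\label{eq:invariant}
\|P_j-m_j\|_\gamma^2\le C_3v_j\eta_j\qquad\text{and}\qquad\Lambda(P_j)\le3\delta .
\end{equation}
\end{lemma}
\begin{proof}
For $j=0$ this holds with probability $1-\beta$, by Chebyshev's inequality. Fix $P_0,\dots,P_{j-1}$ satisfying \eqref{eq:invariant}. We show that $P_j$ satisfies it with probability at least $1-2\beta$. First, the bound in Lemma~\ref{lem:girsanov} is at most
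\begin{equation}\label{eq:klj}
h\sum_{i<j}(\delta^2+C_3v_i\eta_i)\le\sum_{i<j}2C_3hv_i\eta_i=\eta_j-\delta^2\le\eta_j .
\end{equation}

\emph{The previous fit rarely has a large error.} Let $F=m_j-P_{j-1}$. The function $m_j-m_{j-1}$ is the conditional expectation of $a_{s_j}-m_{j-1}(G)$ given $G_{\le j}$, so its norm is at most $\delta$ by Lemma~\ref{lem:structure}(i). Hence, by \eqref{eq:small},
\[
\|F\|_\gamma^2\le2\delta^2+2C_3v_{j-1}\eta_{j-1}\le6C_3v_j\eta_j\le e^{-p}.
\]
Also $\|\nabla F\|\le2L+\psi$ with $\|\psi\|_\gamma\le\Lambda(m_j)+\Lambda(P_{j-1})\le4\delta$. Lemma~\ref{lem:tail} and the choice of $C_4$ give
\begin{equation}\label{eq:tailF}
\int|F|^2\,\one\{|F|^2>v_j\}\,\dd\gamma\le1536\,C_1C_3\ell\,\eta_j+16\delta^2\le v_j\eta_j .
\end{equation}
The factor $C_3$ of the induction hypothesis has disappeared from this bound, which is what lets the induction close. Consider the $\mathcal F_{s_j}$-measurable event
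\[
\mathcal E=\{|F(G)|^2\le v_j,\ \ |a_{s_j}-m_j(G)|^2\le v_j,\ \ \|A_{s_j}\|\le v_j\}.
\]
By \eqref{eq:tailF} and parts (i) and (iv) of Lemma~\ref{lem:structure}, $\Pr[\mathcal E^c]\le\eta_j+2\delta^2\le3\eta_j$.

\emph{The ideal data.} Let $\xi=(X-P_{j-1}(G))\otimes H_j(G)$, so that $\E\xi=P_j^*-P_{j-1}$. Let $Q_0$ be the law of $\xi\one_{\mathcal E}$. For $q\in\mathcal P_j$ of unit norm, conditioning on $\mathcal F_{s_j}$ gives
\[
\E\langle\xi\one_{\mathcal E},q\rangle^2=\E\,\one_{\mathcal E}\Big[q(G)^\top A_{s_j}q(G)+\big((a_{s_j}-P_{j-1}(G))\cdot q(G)\big)^2\Big]\le5v_j .
\]
The same conditioning, followed by Cauchy--Schwarz and \eqref{eq:tailF}, gives
\[
|\E\langle\xi\one_{\mathcal E^c},q\rangle|\le\big(\E\,\one_{\mathcal E^c}|a_{s_j}-P_{j-1}(G)|^2\big)^{1/2}\le\delta+\big(v_j\eta_j+v_j\Pr[\mathcal E^c]\big)^{1/2}\le3\sqrt{v_j\eta_j}.
\]
So the mean of $Q_0$ is within $3\sqrt{v_j\eta_j}$ of $P_j^*-P_{j-1}$.

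\emph{The actual data.} Let $Q$ be the law of $\widehat\xi$. By \eqref{eq:klj} and data processing, $\dhel^2(Q,\mathrm{law}(\xi))\le\eta_j$. Thus $\dhel^2(Q,Q_0)\le(\sqrt{\eta_j}+\sqrt{3\eta_j})^2\le8\eta_j$. By Lemma~\ref{lem:robust}, with probability $1-\beta$,
\[
\|\widetilde P_j-P_j^*\|_\gamma\le C_2\sqrt{v_j\eta_j},
\]
where $C_2$ depends only on the constant in that lemma. So $P_j^*$ is feasible in Step 3. If that step succeeds, then $\Lambda(P_j)^2\le\Lambda(P_j^*)^2+\delta^2\le5\delta^2$, and
\[
\|P_j-m_j\|_\gamma\le2C_2\sqrt{v_j\eta_j}+\delta\le\sqrt{C_3v_j\eta_j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \eqref{eq:invariant} holds for all $j<N$, so that \eqref{eq:klj} holds for $j=N$. Since $\Psi(\hG)\sim\mu_\sigma$, Pinsker's inequality gives
\[
\dtv(\widehat\nu,\mu_\sigma)\le\dtv(\mathrm{law}(G),\mathrm{law}(\hG))\le\sqrt{\eta_N}\le\eps/4 .
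\]
Next, $\Psi(G)-\theta_S/S=S^{-1}\sum_j\int_{s_j}^{s_{j+1}}(P_j(G)-a_s)\dd s$. By Lemma~\ref{lem:girsanov} and \eqref{eq:klj}, its second moment is at most $2\eta_N$. As $\E|\theta_S/S-X|^2=\sigma^2d$, the Wasserstein bound follows.

For density evaluation, map $g$ to the path $\vartheta_j=\sum_{i<j}(\sqrt h\,g_{i+1}+hP_i(g))$, $1\le j\le N$. This map is a bijection, and it can be inverted step by step. The image of $G$ has a density $\widehat\pi$ that is an explicit product of Gaussian densities. The image of $\hG$ is distributed as $(\theta_{s_j})_j$. Its density is $\pi=S^{-d}\mu_\sigma(\vartheta_N/S)\,b$, where $b$ is the density of $(\vartheta_j)_{j<N}$ under a Brownian bridge ending at $\vartheta_N$. Given $y$, draw such a bridge ending at $Sy$ and return $\widehat f(y)=S^d\widehat\pi/b$. Then
\[
\int\E|\widehat f(y)-\mu_\sigma(y)|\,\dd y=\int|\widehat\pi-\pi|\le\eps/2 .
\]

It remains to bound the running time. Each $\mathcal P_j$ has dimension at most $M=d(Nd+1)^D=e^{O(pD)}$, and $N$, $1/\beta$ and $1/\eta_j$ are $e^{O(p)}$. So Steps 1 and 2 take time $e^{O(pD)}$. Step 3 minimizes the expectation of the convex function $P\mapsto(\|\nabla P(g)\|-L)_+^2$, for $g\sim\gamma$, over a Euclidean ball of radius at most $1$. A subgradient has norm at most $2\|P-\E_\gamma P\|_\gamma\|\nabla H_j(g)\|_{\HS}^2$. When the ball contains $P_j^*$, we have $\|P-\E_\gamma P\|_\gamma\le\sqrt{2d}+2$ on it. By hypercontractivity, $\E\|\nabla H_j(g)\|_\HS^4\le9^D(MD)^2$. Hence $e^{O(pD)}$ iterations of projected stochastic subgradient descent give expected suboptimality at most $\beta\delta^2$. By Markov's inequality the step fails with probability at most $\beta$. Finally, $pD=O(Sp^4\ell)=O(\sigma^{-10}\log^5(d/\eps))$.
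\end{proof}

\section{Low-degree Approximation of the Drift}\label{sec:structure}

This section proves Lemma~\ref{lem:structure}. We bound the derivatives of the posterior mean in $\theta$, propagate these bounds through \eqref{eq:ode}, and apply \eqref{eq:hermite}.

\begin{lemma}\label{lem:cumulant}
If $C_P(\pi_{s,\theta})\le\rho$, then $\|\nabla^ka(s,\theta)\|\le k!\,\rho^{(k+1)/2}$ for all $k\ge1$. Also, $\|\nabla^2a(s,\theta)\|^2\le4\rho\|A(s,\theta)\|^2$.
\end{lemma}
\begin{proof}
Let $Y\sim\pi_{s,\theta}$, and let $T$ be a symmetric $k$-tensor with $\|T\|_\HS=1$. Define the Appell polynomial
\[
f(x)=\Big\langle T,\ \nabla_z^k\,\frac{e^{z\cdot x}}{\E e^{z\cdot Y}}\Big|_{z=0}\Big\rangle .
\]
We have $\nabla^kf=k!\,T$. For $j<k$ we have $\E\nabla^jf(Y)=\langle T,\nabla_z^k\rangle z^{\otimes j}|_{z=0}=0$. Applying the Poincar\'e inequality $k$ times gives $\E f(Y)^2\le\rho^k(k!)^2$. For a unit vector $u$,
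\[
\langle T,u\cdot\nabla^ka(s,\theta)\rangle=\Cov(u\cdot Y,f(Y))\le\big(\|A\|\,\E f(Y)^2\big)^{1/2}.
\]
Since $\|A\|\le\rho$, the first claim follows. When $k=2$ we have $\nabla f(x)=2T(x-\E Y)$, so $\E f(Y)^2\le4\rho\|A\|$. This gives the second claim.
\end{proof}

Define
\[
\rho_s=\min\{1/s,\ C_*\ell\|A_s\|\},\qquad K=\max\{1,\ \sup_{s>0}\rho_s\},\qquad w(s)=\max\{s,1/K\}.
\]
By Fact~\ref{fact:poincare}, $\|A_s\|\le C_P(\pi_{s,\theta_s})\le\rho_s\le1/w(s)\le K$. The following is a version of Eldan's estimate for the covariance process.

\begin{lemma}\label{lem:K}
For every integer $q\ge\ell$, we have $\E K^q\le(Cq\ell)^q$.
\end{lemma}
\begin{proof}
Let $\zeta$ be the first time that $\|A_s\|\ge3$, and let $\Gamma_s=\sum_i\int_0^{s\wedge\zeta}\partial_iA\,\dd W^i$. Before time $\zeta$, Lemma~\ref{lem:cumulant} gives $\|\sum_i(\partial_iA)^2\|=\|\nabla^2a\|^2\le C\ell$. For symmetric matrices $\Gamma,E$ we have $\tr(\Gamma^iE\,\Gamma^{2q-2-i}E)\le\tr(\Gamma^{2q-2}E^2)$, by the weighted AM--GM inequality in an eigenbasis of $\Gamma$. So It\^o's formula yields
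\[
\frac{\dd}{\dd s}\E\tr\Gamma_s^{2q}\le q(2q-1)\,C\ell\ \E\tr\Gamma_s^{2q-2}.
\]
By induction, $\E\tr\Gamma_s^{2q}\le d\,(2q-1)!!\,(C\ell s)^q$.

Suppose that $K>t\ge\max\{1,3C_*\ell\}$. Then $\|A_s\|>3$ for some $s<1/t$, so $\zeta<1/t$. Since $A_\zeta\preceq A_0+\Gamma_\zeta$ and $A_0\preceq2I$, we get $\|\Gamma_{1/t}\|\ge1$. Using $d\le e^q$, we conclude that $\Pr[K>t]\le(Cq\ell/t)^q$. For smaller $t$ this bound is trivial. Apply it with $2q$ in place of $q$ and integrate.
\end{proof}

Let $\mathcal H=L^2([0,S];\R^d)$. For $g\in\mathcal H$, replace $W_s$ by $W_s+\int_0^sg$ in \eqref{eq:ode}. The solution depends smoothly on $g$. We write $\Der^k\theta_s$ and $\Der^ka_s$ for the $k$-th derivatives at $g=0$.

\begin{lemma}\label{lem:derivs}
For all $s\le S$ and $k\ge1$, we have $\|\Der^ka_s\|\le S^{-1/2}\,k!\,(C\sqrt{KS})^k$.
\end{lemma}
\begin{proof}
It suffices to prove the bound on each finite-dimensional subspace of $\mathcal H$. By the chain rule, $\Der^ka_s/k!$ is the symmetrization of
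\[
\sum_{i\ge1}\ \sum_{\substack{k_1+\dots+k_i=k\\k_1,\dots,k_i\ge1}}\frac{\nabla^ia(s,\theta_s)}{i!}\circ\Big(\frac{\Der^{k_1}\theta_s}{k_1!}\otimes\cdots\otimes\frac{\Der^{k_i}\theta_s}{k_i!}\Big).
\]
Operator norms multiply under tensor products, and symmetrization does not increase them. Fix $n\ge1$, put $z=1/(8e^3\sqrt{KS})$, and let
\[
y(s)=\sum_{k=1}^n\frac{\|\Der^k\theta_s\|}{k!}z^k,\qquad x(s)=\sum_{k=1}^n\frac{\|\Der^ka_s\|}{k!}z^k .
\]
The map $g\mapsto\int_0^sg$ has norm $\sqrt s$. So Lemma~\ref{lem:cumulant} and \eqref{eq:ode} give
\begin{equation}\label{eq:majorant}
x(s)\le\sum_{i\ge1}w(s)^{-(i+1)/2}\,y(s)^i,\qquad y(s)\le z\sqrt s+\int_0^sx(u)\,\dd u .
\end{equation}

Suppose that $y\le w/(2\sqrt S)$ on $[0,s]$. Since $w\le S$, the ratio of the geometric series in \eqref{eq:majorant} is at most $\frac12\sqrt{w/S}\le\frac12$ there. Hence $x\le by$ on $[0,s]$, where $b=1/w+1/\sqrt{wS}$. We have $\int_u^sb\le3+\ln(w(s)/w(u))$, so Gr\"onwall's inequality gives
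\[
y(s)\le\int_0^s\frac{z}{2\sqrt u}\,e^{\int_u^sb}\,\dd u\le e^3z\,w(s)\int_0^\infty\frac{\dd u}{2\sqrt u\,w(u)}=2e^3z\sqrt K\,w(s)=\frac{w(s)}{4\sqrt S}.
\]
Since $y$ is continuous and $y(0)=0$, this bound holds on all of $[0,S]$. Therefore $x\le2y/w\le S^{-1/2}$, and so $\|\Der^ka_s\|\le S^{-1/2}k!\,z^{-k}$ for $k\le n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
The path $W$ is the sum of its piecewise linear interpolation, which is determined by $G$, and of independent Brownian bridges. Translating $G$ by $(x_1,\dots,x_N)$ corresponds to the step function $g\in\mathcal H$ with values $x_i/\sqrt h$, and this correspondence is an isometry. So $\nabla^km_j(G)$ is the conditional expectation of the restriction of $\Der^ka_{s_j}$ to step functions. Throughout the proof, let $k=3p$.

We start with the Lipschitz bounds. By Lemma~\ref{lem:derivs}, $\|\nabla m_j(G)\|\le\E[C\sqrt K\mid G]$. For $C_1$ large, Jensen's inequality and Lemma~\ref{lem:K} give
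\[
\Lambda(m_j)^2\le\E(C\sqrt K-L)_+^2\le L^2\,\E(C^2K/L^2)^{k}\le L^2e^{-3p}\le\delta^2 .
\]
In the same way, $\Pr[K>L^2]\le\delta^2$. Since $\|A_s\|\le\min\{K,1/s\}$, this proves (iv).

Next, summing over the $d$ output coordinates, Lemmas~\ref{lem:derivs} and~\ref{lem:K} give
\[
\int\|\nabla^km_j\|_\HS^2\,\dd\gamma\le d\,(k!)^2(CS)^k\,\E K^k\le d\,(CSk^3\ell)^k .
\]
Since $D\ge2k$, identity \eqref{eq:hermite} implies, for $C_1$ large,
\[
\|m_j-P_j^*\|_\gamma^2\le\int\|\nabla(m_j-P_j^*)\|_\HS^2\,\dd\gamma\le(2/D)^{k-1}\,d\,(CSk^3\ell)^k\le dDe^{-3p}\le\delta^2 .
\]
This proves (ii). It also gives $\Lambda(P_j^*)\le\Lambda(m_j)+\delta$, which completes (iii).

For (i), let $t=s_j$ and $s\in[t,t+h]$. The martingale property gives
\[
\E|a_s-m_j(G)|^2=\E|a_s-a_t|^2+\E|a_t-m_j(G)|^2 .
\]
By Fact~\ref{fact:sl}, the first term is at most $hd\,\E K^2$. For the second, note that $\Der a_t[g]=\int_0^tJ(r)g(r)\dd r$, where $J(t)=A_t$ and $J'(r)=-J(r)A_r$. We have
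\[
\|J(r)\|\le\frac1{w(t)}\exp\Big(\int_r^t\frac{\dd u}{w(u)}\Big)\le\frac e{w(r)}\le eK .
\]
So $J$ is $eK^2$-Lipschitz on $[0,t]$, and each of its rows is within $eK^2h\sqrt S$ of a step function in $\mathcal H$. The Cameron--Martin space of the bridges is the orthogonal complement of the step functions. The Gaussian Poincar\'e inequality, applied conditionally on $G$, therefore gives $\E|a_t-m_j(G)|^2\le e^2dSh^2\,\E K^4$. Since $\E K^4\le C\ell^8\le Cd$ and $h\le\delta^3$, the two terms sum to at most $Cd^2S\delta^3\le\delta^2$.
\end{proof}

\section{Sample Complexity}\label{sec:samples}

The upper bound follows from Lemma~\ref{lem:structure} by a covering argument.

\begin{proof}[Proof of Theorem~\ref{thm:samples}(i)]
Use \eqref{eq:params} with $p=\lceil C_0\ln(dS/\eps)\rceil$. First compute a vector $\bar x$ within distance $1$ of $\E X$, using $O(d/\eps)$ samples. Then $\|P_j^*-\bar x\|_\gamma\le\sqrt{2d}+1$ for all $j$. Take a $\delta$-net of this ball in each $\mathcal P_j$, and form all hypotheses whose maps $P_j$ come from these nets. The logarithm of their number is $e^{O(pD)}$. One of them has $\|P_j-m_j\|_\gamma\le2\delta$ for all $j$, and by Lemma~\ref{lem:girsanov} it satisfies $\KL(\widehat\nu\|\mu_\sigma)\le5S\delta^2$.

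Given $T$ candidates and $O(\eps^{-2}\log(T/\eps))$ samples, the minimum distance estimator~\cite{DL01} has total variation error at most three times the best error plus $\eps/4$, with probability $1-\eps/4$. We apply it to samples from $\mu_\sigma$, obtained by adding noise. The total number of samples is $e^{O(pD)}$, and $pD=O(Sp^5)$.
\end{proof}

For the lower bound we perturb a low-dimensional Gaussian by a random trigonometric polynomial, and amplify the perturbation by taking products.

\begin{lemma}\label{lem:lower}
Let $n$ be an integer and $48\le k\le n/2$. Suppose that $d\ge Cn^2e^{2\sigma^2k}\ln n$ and that $m=(n/k)^{k/12}$ is at least $C$. Then every estimator as in Theorem~\ref{thm:samples}(ii) uses $\Omega(m/d)$ samples.
\end{lemma}
\begin{proof}
Let $\lambda=\sqrt{k/n}$. For $J\subseteq\{1,\dots,n\}$ and $x\in\R^n$, let
\[
\varphi_J(x)=\prod_{i\in J}\sin(\lambda x_i)\prod_{i\notin J}\cos(\lambda x_i).
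\]
Put $\alpha^2=1/(1+3\sigma^2/2)\ge1/3$, and let $Ug(x)=\E g(\alpha x+\sqrt{1-\alpha^2}Z)$, where $Z\sim\gamma$. If $X$ has law $(1+g)\gamma$, then $\alpha(X+\sqrt{3/2}\,\sigma Z)$ has law $(1+Ug)\gamma$. The functions $U\varphi_J$ have different parity patterns, so they are orthogonal. A one-dimensional computation gives
\[
\|U\varphi_J\|_\gamma^2=e^{-(1-\alpha^2)k}\,w_J,\qquad w_J=q^{|J|}(1-q)^{n-|J|},\qquad q=\frac{1-e^{-2\alpha^2\lambda^2}}2\in\Big[\frac k{6n},\frac kn\Big].
\]
Let $\mathcal J=\{J:|J|\ge nq/2\}$. Since $nq\ge8$, Chebyshev's inequality gives $\sum_{J\in\mathcal J}w_J\ge1/2$. Also $w_J\le q^{nq/2}\le1/m$ on $\mathcal J$. Define $g_\omega=\sum_{J\in\mathcal J}\omega_J\varphi_J$, where the $\omega_J$ are independent standard Gaussians. Note that $\int g_\omega\,\dd\gamma=0$.

\emph{Smoothness.} We have $\sum_J\varphi_J(x)\varphi_J(y)=\prod_i\cos(\lambda(x_i-y_i))=\E\cos(\lambda\chi\cdot(x-y))$, where $\chi$ is uniform on $\{\pm1\}^n$. So for $|u|\le1$ and $j\le2$, the variance of $\partial_u^jg_\omega(x)$ is at most $\lambda^{2j}\E(\chi\cdot u)^{2j}\le3$. Every partial derivative of $(\varphi_J)_J$ in the variables $\lambda x_i$ is a unit vector. Hence these Gaussian processes are $\poly(n)$-Lipschitz in mean square as functions of $(\lambda x,u)\in[0,2\pi]^n\times\{|u|\le1\}$. By periodicity and Dudley's inequality, with probability at least $1/2$ the functions $|g_\omega|$, $|\nabla g_\omega|$ and $\|\nabla^2g_\omega\|$ are everywhere at most $R=C\sqrt{n\ln n}$. Call such $\omega$ good. For good $\omega$, the potential of the distribution $\pi_\omega=(1+g_\omega/(8R))\gamma$ has Hessian between $\frac23I$ and $\frac43I$.

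\emph{Packing.} For any fixed $\omega'$, Anderson's inequality and the lower tail bound for weighted chi-squared variables~\cite[Lemma 1]{LM00} give
\[
\Pr\Big[\sum_{\mathcal J}w_J(\omega_J-\omega_J')^2\le\tfrac14\Big]\le\Pr\Big[\sum_{\mathcal J}w_J(\omega_J^2-1)\le-\tfrac14\Big]\le\exp\Big(-\frac1{64\sum_{\mathcal J}w_J^2}\Big)\le e^{-m/64}.
\]
So there is a set $\Theta$ of at least $e^{m/64}/2$ good vectors, any two of which satisfy $\|U(g_\omega-g_{\omega'})\|_\gamma^2\ge e^{-2\sigma^2k}/4$. The smoothed versions of $\pi_\omega$ and $\pi_{\omega'}$ have densities at most $9/8$ with respect to $\gamma$. Their squared Hellinger distance is therefore at least $ce^{-2\sigma^2k}/(n\ln n)$.

\emph{Amplification.} Let $\mu^\omega$ be the product of $\lfloor d/n\rfloor$ copies of $\pi_\omega$, padded with standard Gaussian coordinates and scaled by $\sqrt{2/3}$. It is $2$-conditioned. The quantity $1-\dhel^2$ is multiplicative under products, so the assumption on $d$ gives $\dtv(\mu^\omega_\sigma,\mu^{\omega'}_\sigma)\ge1-1/e>1/2$ for distinct $\omega,\omega'\in\Theta$. The estimator thus identifies $\omega\in\Theta$ with probability $2/3$. Each $\mu^\omega$ has KL divergence at most $d$ from $N(0,\frac23I)$, and Fano's inequality completes the proof.
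\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:samples}(ii)]
If $\sigma\ge d^{-1/20}$, apply Lemma~\ref{lem:lower} with $n=\lceil d^{1/4}\rceil$ and $k=\sigma^{-2}\ell/8$. Then $e^{2\sigma^2k}=d^{1/4}$ and $n/k\ge d^{1/10}$, so $m/d=\exp(\Omega(\sigma^{-2}\ell^2))$. Otherwise take $n=\lfloor c\sqrt{d/\ell}\rfloor$ and $k=\min\{\sigma^{-2},n/2\}$. Then $\sigma^2k\le1$ and $k\ge d^{1/10}$, so $m/d\ge2^{k/12}/d=\exp(\Omega(k))$.
\end{proof}

\section{Learning Well-conditioned Densities via Regression}\label{sec:well}

This section proves Theorem~\ref{thm:well}. Here $\mu$ is $1$-strongly log-concave, and we show that the drift is close to a polynomial in $\theta_s$ itself. We take $p=\lceil C_0\ln(dS/\eps)\rceil$ and keep $\delta,N,h,s_j$ from \eqref{eq:params}. Polynomial approximation and least squares commute with translations, so in the analysis we assume $\E X=0$.

Let $\nu_t=\mu*N(0,tI)$, which is $(1+t)^{-1}$-strongly log-concave, and let $U_rg(y)=\E g(y+\sqrt rZ)$. We use two standard facts about log-concave laws~\cite{CW01}. A polynomial $f$ of degree $i$ satisfies $\|f\|_{L^4}\le C^i\|f\|_{L^2}$. A linear function or a norm satisfies $\|f\|_{L^q}\le Cq\|f\|_{L^2}$.

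\begin{lemma}\label{lem:jackson}
Let $t,r>0$ and $g\in L^2(\nu_{t+r})$. The distance in $L^2(\nu_t)$ from $U_rg$ to the polynomials of degree at most $n$ is at most $(1+\frac r{1+t})^{-n/2}\|g\|_{L^2(\nu_{t+r})}$.
\end{lemma}
\begin{proof}
Let $Y\sim\nu_t$, and let $f$ be orthogonal in $L^2(\nu_t)$ to all polynomials of degree at most $n$. Put $u_r(y)=\E[f(Y)\mid Y+\sqrt rZ=y]$ and $\Phi(r)=\int u_r^2\,\dd\nu_{t+r}$. By duality it suffices to show that $\Phi(r)\le(1+\frac r{1+t})^{-n}\Phi(0)$. By density we may take $f$ to be a nonzero polynomial. Then $\Phi>0$. Since $\mu$ has compact support, $u_r$ and its derivatives grow polynomially, which justifies the integrations by parts below.

Write $\nu_{t+r}=e^{-V_r}$. Both $e^{-V_r}$ and $u_re^{-V_r}$ solve the heat equation, so $\partial_ru=\frac12\Delta u-\nabla V_r\cdot\nabla u$. With all integrals taken against $\nu_{t+r}$, this gives
\[
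\Phi'=-\int|\nabla u|^2,\qquad\Phi''=\int\|\nabla^2u\|_\HS^2+2\int\nabla u^\top\nabla^2V_r\nabla u .
\]
Let $\mathcal L=\Delta-\nabla V_r\cdot\nabla$, so that $\Phi'=\int u\,\mathcal Lu$. By Bochner's formula and Cauchy--Schwarz,
\[
\Phi''=\int(\mathcal Lu)^2+\int\nabla u^\top\nabla^2V_r\nabla u\ge\frac{(\Phi')^2}\Phi-\frac{\Phi'}{1+t+r}.
\]
This says that $\ln\Phi$ is a convex function of $\ln(1+t+r)$.

The density of $Y/\sqrt r+Z$ with respect to $\gamma$ at $z$ is $\E e^{z\cdot Y/\sqrt r-|Y|^2/(2r)}$, which is at least $e^{-\E|Y|^2/(2r)}$ by Jensen's inequality. With $\widetilde Y$ an independent copy of $Y$, it follows that
\[
\Phi(r)\le e^{\E|Y|^2/(2r)}\ \E\big[f(Y)f(\widetilde Y)e^{Y\cdot\widetilde Y/r}\big].
\]
The terms of order at most $n$ in the expansion of $e^{Y\cdot\widetilde Y/r}$ contribute nothing, and $Y$ is subgaussian. So $\Phi(r)=O(r^{-n})$ as $r\to\infty$. The convex function above therefore has slope at most $-n$ everywhere, which is the claim.
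\end{proof}

\begin{lemma}\label{lem:score}
For $h\le s\le S$ there is a polynomial map $P$ of degree $O(Sp^4)$ with $\E|a_s-P(\theta_s)|^2\le\delta^2$.
\end{lemma}
\begin{proof}
Let $t=1/s$, $Y=t\theta_s\sim\nu_t$ and $b(y)=a(s,sy)$. Each $\pi_{s,\theta}$ has Poincar\'e constant at most $\min\{1,t\}$. By Lemma~\ref{lem:cumulant}, $\|\nabla^jb\|_\HS\le\sqrt d\,j!\,t^{-j/2}$ for $j\ge1$. Put $k=3p$, $r=t/(ek)^2$ and $Y'=Y+\sqrt rZ$.

We first approximate $b$ given $Y'$. Let $f_{Y'}(y)=\sum_{j<k}T_j[y^{\otimes j}]/j!$ be the polynomial map with $\E[\nabla^j(b-f_{Y'})(Y)\mid Y']=0$ for all $j<k$. Its coefficients solve the triangular system
\[
T_j=\E[\nabla^jb(Y)\mid Y']-\sum_{j<i<k}\frac{T_i\big[\E[Y^{\otimes(i-j)}\mid Y']\big]}{(i-j)!}.
\]
The law of $Y$ given $Y'$ is $(1/r)$-strongly log-concave. Applying its Poincar\'e inequality $k$ times gives
\[
\E|b(Y)-f_{Y'}(Y)|^2\le d\,(k!)^2(r/t)^k\le de^{-2k}\le\delta^2/4 .
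\]
Let $R=1+\E[|X|^k+|Y|^k\mid Y']^{1/k}$. Downward induction on $j$ gives $\|T_j\|_\HS\le\sqrt d\,k!\,S^kR\,(2R)^{k-j}$. Write $f_{Y'}(y)=\sum_{|\alpha|<k}g_\alpha(Y')y^\alpha$. Since $t\le1/h=e^{O(p)}$, each $g_\alpha$ has norm $e^{O(p^2)}$ in $L^2(\nu_{t+r})$, and there are $e^{O(p^2)}$ of them. Averaging over $Z$, we find that $b$ is within $\delta/2$ of $\sum_\alpha y^\alpha\,U_rg_\alpha(y)$ in $L^2(\nu_t)$.

Now expand a coordinate of $U_rg_\alpha$ as $\sum_iq_i$, where $q_i$ has degree $i$ and is orthogonal in $L^2(\nu_t)$ to all polynomials of lower degree. Since $r/(1+t)\ge c/(Sp^2)$, Lemma~\ref{lem:jackson} gives $\|q_i\|_{L^2}\le e^{O(p^2)-ci/(Sp^2)}$. By H\"older's inequality, for $i\ge1$,
\[
\|y^\alpha q_i\|_{L^2}\le\|y^\alpha\|_{L^{4i}}\,\|q_i\|_{L^2}^{1-1/i}\,\|q_i\|_{L^4}^{1/i}\le(Cik\sqrt{1+t})^k\,\|q_i\|_{L^2}.
\]
So discarding all terms with $i>n$ costs at most $e^{O(p^2)}\sum_{i>n}i^ke^{-ci/(Sp^2)}$ in total. This is at most $\delta/2$ for $n=CSp^4$.
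\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:well}]
Let $n=O(Sp^4)$ be the degree in Lemma~\ref{lem:score}, and let $P_0$ be the empirical mean. For $1\le j<N$, generate pairs $(X,\theta_{s_j})$ from the samples, and let $P_j$ be the least squares fit of $X$ by a polynomial of degree $n$ in $\theta_{s_j}$. The law of $\theta_{s_j}$ is log-concave, so its orthonormal polynomials of degree at most $n$ have $L^4$ norm at most $C^n$. There are at most $(d+1)^n$ of them. Apply Chebyshev's inequality to the empirical Gram matrix and cross moments in this basis. With $e^{O(n\ell)}$ samples and time, and with probability $1-\eps/2$, every $P_j$ is within $\delta$ in $L^2$ of the population fit. By Lemma~\ref{lem:score}, $\E|a_{s_j}-P_j(\theta_{s_j})|^2\le4\delta^2$.

Let $\widehat\nu$ be the law of $\vartheta_N/S$, where $\vartheta_0=0$ and $\vartheta_{j+1}=\vartheta_j+hP_j(\vartheta_j)+\sqrt hZ_{j+1}$. Since $\|A_s\|\le1$, Girsanov's theorem gives
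\[
\KL(\mu_\sigma\|\widehat\nu)\le\frac12\sum_j\int_{s_j}^{s_{j+1}}\E|a_s-P_j(\theta_{s_j})|^2\,\dd s\le S(hd+4\delta^2)\le\eps^2/4 .
\]
As $n\ell=O(Sp^5)$, the first claim follows from Pinsker's inequality.

Finally, let $\mu$ be $\kappa$-conditioned, with density $f=e^{-V}$. Then $\Delta f=(|\nabla V|^2-\Delta V)f$ and $\E_\mu|\nabla V|^2=\E_\mu\Delta V\le\kappa d$. By Bochner's formula,
\[
\|\Delta f\|_{L^1}^2\le\E_\mu(\Delta V-|\nabla V|^2)^2=\E_\mu\|\nabla^2V\|_\HS^2+\E_\mu\nabla V^\top\nabla^2V\,\nabla V\le2\kappa^2d .
\]
The heat flow contracts $L^1$, so $\dtv(\mu,\mu_\sigma)\le\frac{\sigma^2}4\|\Delta f\|_{L^1}\le\sigma^2\kappa\sqrt d/2$. Apply the first claim with $\sigma^2=\eps/(\kappa\sqrt d)$ and accuracy $\eps/2$.
\end{proof}

\section{Conclusions}\label{sec:conc}

We have shown that the exponential cost of log-concave density estimation comes from very fine scales. At any fixed resolution, every log-concave distribution can be learned in quasi-polynomial time, and a quasi-polynomial number of samples is necessary.

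Several questions remain open. For general log-concave densities, the exponent of our running time scales as $\sigma^{-10}$, while that of the sample complexity scales as $\sigma^{-2}$. Can the two be matched, as they are in the strongly log-concave case? For constant $\sigma$ and $\eps$, the logarithm of the sample complexity lies between $\log^2d$ and $\log^5d$, and we do not know the right power. Finally, our hypotheses need not be log-concave. It would be valuable to have a proper learner with the same guarantees, perhaps a regularized form of the MLE.

\end{document}
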